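\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,bm,fullpage,enumerate,hyperref}
\newcommand{\upd}{\mathrm{d}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\So}{\Sigma^\circ}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\allowdisplaybreaks[1]
\begin{document}

\title{Canonical Energy and Exponential Growth for Static\\ Charged Black Holes and Black Branes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider static, non-extremal black holes and black branes in gravity coupled to scalar fields and $p$-form gauge fields, with arbitrary positive kinetic couplings and an arbitrary potential. For these theories Keir argued that a perturbation with negative canonical energy $\mathcal{E}$ cannot become stationary. We prove, in every dimension $D\geq4$ and without spatial symmetry, that negative canonical energy is equivalent to \emph{exponential growth}. The growth arises from compactly supported data, it is seen by a local, gauge-invariant observable, and its optimal rate is given by a variational principle. We then prove the instability half of the Gubser-Mitra conjecture for static branes with exponential growth and with no condition on the potential. Every thermodynamically unstable brane has perturbations growing at a rate at least $ck^2$, for all small wavenumbers $k$. If the speed of sound $c_s$ is imaginary, the rate is at least $(|c_s|-o(1))k$, as predicted by hydrodynamics.
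\end{abstract}

\section{Introduction}

In more than four dimensions, many black objects are unstable. The first examples were the black strings and branes of Gregory and Laflamme \cite{GL}, and Gubser and Mitra \cite{GM} proposed that the instability of such extended horizons is governed by their thermodynamics. Solving the linearised field equations is rarely practical once matter is present, so one would like a criterion which can be tested on initial data.

Hollands and Wald \cite{HW} found such a criterion in vacuum, in terms of a quadratic form $\mathcal{E}$, the \emph{canonical energy}. Keir \cite{Keir} extended it to gravity coupled to scalars and $p$-form gauge fields, and applied it to thermodynamically unstable charged branes. In both papers, the conclusion drawn from $\mathcal{E}<0$ is that the perturbation cannot settle down to a stationary one. As Keir points out, this does not show that anything grows. His argument also passes through null infinity, and is established only for even $D\geq6$. Finally, his treatment of branes needs either a pointwise upper bound on the scalar potential $V$, or the conditions $V_{,A}\phi^A\geq V$ and $F_{A[B,C]}=0$ on the couplings in (\ref{lag}) below.

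The closest result on growth is due to Prabhu and Wald \cite{PW}. For \emph{vacuum} black holes with a $t$- or $(t\text{-}\phi)$-reflection symmetry, they showed that the kinetic part of $\mathcal{E}$ is positive. They deduced that a perturbation of negative energy which is \emph{the time derivative of another perturbation} grows exponentially, in a norm defined by an integral over the whole exterior. With matter, there is a variational principle for spherically symmetric perturbations of spherically symmetric solutions \cite{SW}. A growing mode has been constructed rigorously for the five-dimensional Schwarzschild string \cite{Coll}. For charged branes, there are Euclidean, numerical and analytic studies of the threshold in particular families \cite{Reall,HKL,Miyamoto}, and there are hydrodynamic expansions, which predict unstable sound or diffusion modes \cite{Buchel,CEH,EHNO,DGP}.

In this paper we prove two theorems for the static solutions of Keir's theories. Theorem \ref{main} shows that $\mathcal{E}$ takes a negative value if and only if some compactly supported perturbation grows exponentially. It holds for all $D\geq4$ and all potentials. The perturbation need not be a time derivative, and it grows on a fixed compact region in every gauge, so the theorem also strengthens the static vacuum case of \cite{PW}. Theorem \ref{GMthm} shows that thermodynamically unstable branes are exponentially unstable at all long wavelengths, with lower bounds on the rate. For sound waves the bound has exactly the coefficient predicted by hydrodynamics.

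From \cite{PW} we take the splitting of $\mathcal{E}$ into kinetic and potential parts, the use of maximal slicing to prove positivity of the former, and the idea of using it as an inner product. The proof of growth is a virial and logarithmic convexity argument of a classical kind \cite{LMP,Levine}. The idea of modulating a change of thermodynamic parameters along the brane is from \cite{HW}. Two further ingredients are needed. One is an approximation theorem which moves the support of a perturbation away from the horizon. The other is a way of solving the Hamiltonian constraint on a brane by a first order equation in which $V$ does not appear.

In units with $16\pi G=1$, the Lagrangian is
\begin{equation}
\mathcal{L}=*\Big(R-\tfrac12F_{AB}(\phi)\,\upd\phi^A\cdot\upd\phi^B-V(\phi)-\tfrac12G_{IJ}(\phi)\,H^I\cdot H^J\Big),\qquad H^I=\upd A^I .\label{lag}
\end{equation}
The dot is the usual inner product of forms. The functions $F$, $G$ and $V$ are smooth, and $F$ and $G$ are positive definite. The $A^I$ may have different degrees, with $G$ coupling only forms of equal degree. We usually suppress the indices $A$ and $I$.

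\section{The Spacetimes Under Consideration}\label{spacetimes}

Let $\Sigma$ be a connected, oriented manifold of dimension $d=D-1$, with compact, connected boundary $B$ and interior $\So$. The exterior of the black hole is $\mathbb{R}\times\So$, with metric
\[
-N^2\upd t^2+h .
\]
All fields are independent of $t$ and smooth up to $B$. The lapse $N$ is positive on $\So$ and vanishes on the bifurcation surface $B$, where $|\upd N|=\kappa>0$. We write $\mathcal{A}$ for the area of $B$. Derivatives, traces and integrals refer to $h$ unless otherwise stated.
\\[8pt]
{\bf Asymptotics}
Outside a compact set, $\Sigma$ is the product of the exterior of a ball in $\mathbb{R}^n$, $n\geq3$, with a flat torus $T^{d-n}$. The case $n=d$ is allowed. Let $\jx\geq1$ be a smooth function equal to $|x|$ for large $|x|$. We write $\mathcal{O}(\jx^s)$ for a tensor whose $j$th derivatives are bounded by multiples of $\jx^{s-j}$. We assume that
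\begin{equation}
h-h_{\rm flat},\quad N-1,\quad \phi\ =\ \mathcal{O}(\jx^{2-n}),\qquad H=\mathcal{O}(\jx^{1-n}).\label{falloff}
\end{equation}
The field equations then give $V(\phi),V_{,A}(\phi)=\mathcal{O}(\jx^{-n})$. The optical metric $N^{-2}h$ is complete, so the exterior is globally hyperbolic, and the causal future of a compact subset of $\So$ meets each slice in a compact subset of $\So$.
\\[8pt]
{\bf Electric and Magnetic Fields}
We take the background to be magnetic, $\imath_{\partial_t}H=0$. The forms $H^I$ are closed but need not be exact. Electric solutions are included by duality, since the forms $G_{IJ}*H^J$ obey the field equations of a theory of the type (\ref{lag}), with $G$ replaced by $G^{-1}$. Thus our results apply whenever the gauge fields split into a purely electric set and a purely magnetic set which are not coupled by $G$. In that case $H$ and $A$ denote the fields obtained by dualising the electric set.

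\section{Variations and the Canonical Energy}

On time-symmetric data $(h,\phi,H)$, the Hamiltonian constraint is the vanishing of
\[
\mathcal{C}=-R(h)+\tfrac12F\,\upd\phi\cdot\upd\phi+V+\tfrac12G\,H\cdot H .
\]
We write $u=(q,\psi,a)$ for the perturbation $\delta h=q$, $\delta\phi=\psi$, $\delta H=\upd a$. The linearisation of $\mathcal{C}$ is
\begin{equation}
\sC u=-\nabla^a\nabla^bq_{ab}+\Delta\tr q+F\,\upd\phi\cdot\upd\psi+G\,H\cdot\upd a+(\text{terms algebraic in }q,\psi).\label{C}
\end{equation}
The perturbed momenta, divided by $\sqrt h$, are $y=(P,\varpi,\Pi)$, and $\langle y,u\rangle=\int(P\cdot q+\varpi\psi+\Pi\cdot a)$. Stars denote formal adjoints.

The static field equations are $\mathcal{C}=0$ and $\sC^*N=0$. Holding $N$ and $\kappa$ at their background values, define
\[
\mathcal{V}(h,\phi,H)=\int_\Sigma N\mathcal{C}-2\kappa\mathcal{A}.
\]
If $u$ is smooth up to $B$ and vanishes near infinity, integration by parts gives
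\begin{equation}
\int_\Sigma N\,\sC u=\kappa\int_B\tr_Bq=2\kappa\,\delta\mathcal{A}.\label{first}
\end{equation}
So $\mathcal{V}$ is stationary at the background. Let $U$ be its second variation, a symmetric bilinear form. It defines an operator $\mathcal{U}$ by $U(u,u')=\langle\mathcal{U}u,u'\rangle$ for $u'$ compactly supported in $\So$. We also define
\begin{align*}
\mathcal{K}y&=N\Big(2P-\tfrac{2}{d-1}(\tr P)h,\ F^{-1}\varpi,\ G^{-1}\Pi\Big),\qquad K(y,y')=\langle y,\mathcal{K}y'\rangle,\\
\Gamma(\xi,\Lambda)&=\big(\mathscr{L}_\xi h,\ \xi(\phi),\ \imath_\xi H+\upd\Lambda\big).
\end{align*}
We abbreviate $\Gamma\xi=\Gamma(\xi,0)$, $U(u)=U(u,u)$ and $K(y)=K(y,y)$.

\subsection{The Linearised Equations}

The background momenta vanish, so the linearised Hamilton equations and constraints are
\begin{equation}
\dot u=\mathcal{K}y+\Gamma(\xi,\Lambda),\qquad \dot y=-\mathcal{U}u-\sC^*\delta N,\qquad \sC u=0,\qquad\Gamma^*y=0 .\label{eom}
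\end{equation}
Here $\xi$ is the perturbed shift and $\Lambda$ comes from the time components of $\delta A$. The last equation contains the momentum constraint and the Gauss laws. A gauge transformation adds a term $\Gamma(\xi',\Lambda')$ to $u$ and a term $\sC^*f$ to $y$.

We will need the identities
\begin{gather}
\sC\,\Gamma(\xi,\Lambda)=0,\qquad U\big(\Gamma(\xi,\Lambda),u\big)=-\int\xi(N)\,\sC u,\label{id1}\\
\mathcal{K}\sC^*(Nf)=-\Gamma(N^2\nabla f).\label{id2}
\end{gather}
The first expresses the covariance of $\mathcal{C}$. The second holds when $(\xi,\Lambda)$ vanishes near infinity and $\xi$ is tangent to $B$. Indeed, at \emph{any} configuration the variation of $\mathcal{V}$ under $(\xi,\Lambda)$ is $-\int\xi(N)\mathcal{C}$, and we differentiate this relation in the direction $u$. To prove (\ref{id2}), set $Y=N^2\nabla f$. Since $\sC^*N=0$, only terms in which $f$ is differentiated survive in $\sC^*(Nf)$, and (\ref{C}) gives
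\begin{equation}
\sC^*(Nf)=N^{-1}\big(-\nabla_{(a}Y_{b)}+h_{ab}\dv Y,\ -F\,Y(\phi),\ -G\,\imath_YH\big).\label{Cstar}
\end{equation}
Applying $\mathcal{K}$ yields (\ref{id2}). Note that $V$ has dropped out. The adjoint of (\ref{id2}) shows that $\sC\mathcal{K}y=0$ whenever $\Gamma^*y=0$. It also shows that, for a traceless perturbation $w$ of the metric alone,
\begin{equation}
N\,\sC w=-\dv\big(N^2\dv(w/N)\big).\label{traceless}
\end{equation}

Let $\mathcal{X}$ be the space of smooth $u$, compactly supported in $\So$, with $\sC u=0$. Let $\mathcal{Y}$ be the space of such $y$ with $\Gamma^*y=0$. We call data in $\mathcal{X}\times\mathcal{Y}$ \emph{compactly supported}. In the de Donder and Lorenz gauges, the linearised field equations are a system of wave equations which propagates the gauge conditions. Hence such data have a smooth, global development supported in the causal future and past of their support (see \cite{BGP,HS}). This solution of (\ref{eom}) stays in $\mathcal{X}\times\mathcal{Y}$.

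\subsection{Energy and Observables}

By (\ref{eom})--(\ref{id2}), the symplectic product $\langle y_1,u_2\rangle-\langle y_2,u_1\rangle$ of two solutions is conserved, provided one of them is compactly supported. The product of a compactly supported solution with its time derivative is the \emph{canonical energy}
\begin{equation}
\mathcal{E}=K(y)+U(u).\label{E}
\end{equation}

We also allow data which reach the horizon. We call $(u,y)$ \emph{admissible} if it is smooth up to $B$, vanishes near infinity, satisfies the constraints, and leaves the mean curvature of $B$ in $\Sigma$ unperturbed. The last requirement follows from the usual gauge condition that the null expansions of $B$ are unperturbed \cite{PW}. The restriction at infinity is also made in \cite[\S7.1]{Keir}. Admissible data leave the mass and charges unchanged at first order, and $\delta\mathcal{A}=0$ by (\ref{first}). For them, (\ref{E}) is the second variation of the Hamiltonian with its horizon term, which is the canonical energy of \cite{HW,Keir}.

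Each fixed $(u',y')\in\mathcal{X}\times\mathcal{Y}$ defines a \emph{local observable}
\begin{equation}
O(t)=\langle y',u(t)\rangle-\langle y(t),u'\rangle .\label{obs}
\end{equation}
It is invariant under all smooth gauge transformations, with no condition at $B$ or at infinity. It is bounded by a constant times the $C^1$ norm of the spacetime perturbation at time $t$ on a fixed compact subset of $\So$. Growth of $O$ therefore forces growth of that norm in every gauge.

\section{Gauge Choice at the Horizon}\label{gauge}

On a collar $0\leq r\leq r_0$ of $B$, write $h=\upd r^2+\sigma(r)$ and $b=\frac12\partial_r\sigma$. The equation $\sC^*N=0$ shows that $\nabla\nabla N$, $\nabla N\cdot\nabla\phi$ and $\imath_{\nabla N}H$ vanish on $B$. Therefore $b$, $\partial_r\phi$ and $\imath_{\partial_r}H$ are $O(r)$. For any metric of this form,
\begin{equation}
-R=-R(\sigma)+2\partial_r\tr b+(\tr b)^2+|b|^2 .\label{gauss}
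\end{equation}

We call $u$ \emph{Gaussian} where $q(\partial_r,\cdot)=0$. Any $u$ can be made Gaussian on the collar by adding $\Gamma\xi$, where
\[
2\partial_r\xi^r=-q_{rr},\qquad \sigma_{ij}\partial_r\xi^j+\partial_i\xi^r=-q_{ri},\qquad \xi^r|_B=0,
\]
$i,j$ are indices on $B$, and $\xi$ is cut off beyond the collar. The tangential part of $\xi|_B$ is free. Choosing it to be a suitable gradient, we make $\tr q$ constant on $B$. In this gauge the perturbed mean curvature of $B$ is $\frac12\partial_r\tr q$. If it vanishes, then
\begin{equation}
\tr q=2\,\delta\mathcal{A}/\mathcal{A}+O(r^2).\label{tr}
\end{equation}

We use three cut-off functions. The first is $\chi_L=\chi(L^{-1}\log r)$, where $\chi=0$ on $(-\infty,-2]$ and $\chi=1$ on $[-1,\infty)$. It vanishes for $r\leq e^{-2L}$, equals $1$ for $r\geq e^{-L}$, and satisfies $|\partial_r^j\chi_L|\lesssim r^{-j}L^{-1}$ for $j\geq1$. In particular $\int N|\nabla\chi_L|^2\lesssim1/L$. The second is $\eta_R=\eta(|x|/R)$, equal to $1$ for $|x|\leq R$ and to $0$ for $|x|\geq2R$. The third is a fixed function $\vartheta(r)$, equal to $1$ for $r\leq r_0/2$ and supported in $r<r_0$. We also use the norms
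\[
\tn{u}^2=\int N\big(|\nabla q|^2+|\nabla\psi|^2+|\upd a|^2\big)+\jx^{-2}\big(|q|^2+|\psi|^2\big),\qquad \|w\|_1^2=\int|\nabla w|^2+\jx^{-2}|w|^2 .
\]

\begin{lemma}\label{bounds}
The following hold, with constants depending only on pointwise bounds for the background.
\begin{enumerate}[(a)]
\item If $u$ and $u'$ are Gaussian for $r\leq r_1\leq r_0$, and $u'$ is supported there, then $|U(u,u')|\lesssim\tn{u}\,\tn{u'}$.
\item If $w$ is a perturbation of the metric alone, compactly supported in $\So$, then $|U(u,w)|\lesssim\tn{u}\,\|w\|_1$.
\item If $u$ is Gaussian near $B$ and $\tr q=O(r^2)$, then $[\sC,\chi_L]u$ and its derivatives along $B$ are $O(1/L)$, with constants linear in the corresponding bounds for $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Insert (\ref{gauss}) into $\mathcal{V}$ and integrate by parts twice in $r$, using $\partial_r\sqrt\sigma=\sqrt\sigma\tr b$. The boundary term at $B$ cancels $-2\kappa\mathcal{A}$. Up to terms independent of $u'$, what remains is
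\[
\int N\Big(-R(\sigma)+|b|^2-(\tr b)^2+\tfrac12F\,\upd\phi\cdot\upd\phi+V+\tfrac12G\,H\cdot H\Big)+2\partial_r^2N .
\]
Take the second variation, and integrate the second derivatives in $R(\sigma)$ by parts along $B$. Tangential derivatives of $N$ are $O(N)$, so every term containing a derivative of $u$ or $u'$ carries a factor $O(N)$.

(b) In $\langle\mathcal{U}u,w\rangle$, integrate by parts in the terms of the form $Nw\nabla\nabla q$ and $w\nabla N\nabla q$. We are left with terms in which every derivative of $u$ carries a factor $N$. By (\ref{falloff}), the coefficients of terms with one derivative are $O(\jx^{-1})$, and those of terms with none are $O(\jx^{-2})$. The term $V_{,AB}$ is absent, because $w$ has no scalar part.

(c) By (\ref{gauss}), the only term in $\sC u$ with two radial derivatives is $\partial_r^2\tr q$. The terms with one radial derivative have coefficients linear in $b$, $\partial_r\phi$ or $\imath_{\partial_r}H$. Thus
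\[
[\sC,\chi_L]u=\chi_L''\tr q+2\chi_L'\partial_r\tr q+\chi_L'\,O(r)\,u=O(1/L).\qedhere
\]
\end{proof}

\section{Properties of the Canonical Energy}

The proof of growth rests on three properties:
\begin{enumerate}
\item The kinetic energy $K$ is non-negative.
\item Each $u\in\mathcal{X}$ defines a functional $y\mapsto\langle y,u\rangle$ on $\mathcal{Y}$ which is bounded with respect to $K$.
\item The potential energy of an admissible perturbation can be approximated by that of elements of $\mathcal{X}$.
\end{enumerate}
The second and third are what allow us to dispense with the restriction to time derivatives.

\subsection{Positivity of the Kinetic Energy}

Define
\[
\|u\|^2=\int N^{-1}\Big(\tfrac12|q|^2+F\psi\psi+G\,a\cdot a\Big).
\]

\begin{lemma}\label{kinetic}
If $y$ is smooth, $\Gamma^*y=0$ and $\int N|y|^2<\infty$ with $\varpi$ and $\Pi$ measured by $F^{-1}$ and $G^{-1}$, then $K(y)\geq0$. Moreover, for each $u\in\mathcal{X}$ there is a least number $T(u)\in[0,\infty)$ such that
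\[
\langle y,u\rangle^2\leq T(u)K(y)\qquad\text{for all }y\in\mathcal{Y}.
\]
We have $T(u)\leq\|u+\Gamma\xi\|^2$ for every smooth $\xi$ which makes the metric part of $u+\Gamma\xi$ traceless.
\end{lemma}

\begin{proof}
Let $P^\circ$ be the traceless part of $P$. Then
\[
K(y)=K_+(y)-\frac{2}{d(d-1)}\int N(\tr P)^2,\qquad K_+(y)=\int N\big(2|P^\circ|^2+F^{-1}\varpi\varpi+G^{-1}\Pi\cdot\Pi\big).
\]
For $f\in C_c^\infty(\So)$, put $y_f=y+\sC^*(Nf)$. By (\ref{id2}), $\Gamma^*y=0$ and $\sC\Gamma=0$, we have $K(y_f)=K(y)$. By (\ref{Cstar}),
\[
\tr P_f=\tr P+(d-1)N^{-1}\dv(N^2\nabla f).
\]
Lemma \ref{range} in appendix \ref{appA} gives a sequence $f_j$ for which this tends to zero in $L^2(N\,\upd v)$. Hence $K(y)=\lim K_+(y_{f_j})\geq0$.

Now let $y\in\mathcal{Y}$, and suppose that $u'=u+\Gamma\xi$ is traceless. The constraints give $\langle y,u\rangle=\langle y,u'\rangle=\langle y_{f_j},u'\rangle$. The last pairing does not involve $\tr P_{f_j}$, so its square is at most $K_+(y_{f_j})\|u'\|^2$. Taking the limit gives the bound on $T(u)$.

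It remains to find one such $\xi$ with $\|\Gamma\xi\|<\infty$. Near infinity, the field $h^{-1/2}|x|^{-n}x^i\partial_i$ is divergence-free and has nonzero flux. Cut it off to obtain a field $\xi_0$ supported near infinity. Then $\|\Gamma\xi_0\|<\infty$, and $\dv\xi_0$ is compactly supported with nonzero integral. For a suitable constant $c$, the function $\tr q+2c\dv\xi_0$ has zero integral. It therefore equals $-2\dv\xi_1$ for some $\xi_1$ compactly supported in $\So$. We take $\xi=c\xi_0+\xi_1$.
\end{proof}

\subsection{Perturbations Supported Away From the Horizon}

\begin{lemma}\label{density}
If $(u,0)$ is admissible, there are $u_L\in\mathcal{X}$ with $U(u_L)\to U(u)$ as $L\to\infty$.
\end{lemma}

\begin{proof}
By (\ref{id1}), the gauge transformation of section \ref{gauge} does not change $U(u)$. So we may assume that $u$ is Gaussian on the collar, with $\tr q=O(r^2)$ by (\ref{tr}). Since $\tn{(1-\chi_L)u}^2=O(1/L)$, Lemma \ref{bounds}(a) gives $U(\chi_Lu)\to U(u)$. By Lemma \ref{bounds}(c), the error $e=\sC(\chi_Lu)$ is bounded, together with its tangential derivatives. It is supported in $e^{-2L}\leq r\leq e^{-L}$.

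We first cancel $e$ on the collar, using the metric perturbation
\[
w=2\,\upd r\odot X+\nu(r)\sigma ,
\]
where $X$ is tangential and $\odot$ is the symmetrised product. Given a function $\beta$ on the collar, let $\bar\beta(r)$ be its mean over the level set of $r$, and define
\[
X=-\upd_\sigma\Delta_\sigma^{-1}(\beta-\bar\beta),\qquad \nu'=2\bar\beta/(d-1).
\]
To first order, $w$ gives the foliation by level sets a shift $X$ and leaves its lapse equal to $1$. So (\ref{gauss}) holds with $\partial_r$ replaced by $\partial_r-\mathscr{L}_X$, and $\delta\tr b=-\dv_\sigma X+\frac{d-1}{2}\nu'=\beta$. Thus $\sC w$ is the sum of $2\partial_r\beta$, terms containing at most one tangential derivative of $X$, and multiples of $\nu$ and $\nu'$.

It follows that $\sC w=-e$ is a linear ordinary differential equation in $r$ for $(\beta,\nu)\in H^s(B)\times\mathbb{R}$. For every $s$, its coefficients are bounded operators which are smooth in $r$ and independent of $L$. Solve it with zero data at $r=0$. The solution vanishes for $r\leq e^{-2L}$. By Gr\"onwall's inequality, $w$ and its tangential derivatives are $O(e^{-L})$. The derivative $\partial_rw$ is bounded for $r\leq e^{-L}$, and all derivatives of $w$ are $O(e^{-L})$ for $r\geq e^{-L}$. Hence $\|\vartheta w\|_1\to0$, and Lemma \ref{bounds}(b) gives $U(\chi_Lu+\vartheta w)\to U(u)$.

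The remaining error is $\sC(\chi_Lu+\vartheta w)=[\sC,\vartheta]w$. It is supported in the fixed shell $r_0/2\leq r\leq r_0$, and tends to zero in $C^\infty$. It is also the image under $\sC$ of a perturbation compactly supported in $\So$. By Lemma \ref{local} in appendix \ref{appB}, it equals $\sC w'$, where $w'\to0$ in $C^\infty$ with support in a fixed compact subset of $\So$. We take $u_L=\chi_Lu+\vartheta w-w'$.
\end{proof}

\section{Stability and Instability}

By (\ref{id1}), $\mathcal{U}u\in\mathcal{Y}$ for $u\in\mathcal{X}$. If $T(u)=0$, it follows that $U(u)=\langle\mathcal{U}u,u\rangle=0$. We may therefore define $\lambda_*\in[0,\infty]$ by
\begin{equation}
\lambda_*^2=\sup\big\{-U(u)/T(u)\ :\ u\in\mathcal{X},\ U(u)<0\big\},\label{rayleigh}
\end{equation}
with $\lambda_*=0$ if the set is empty.

\begin{theorem}\label{main}
Consider any static solution of the kind described in section \ref{spacetimes}.
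\begin{enumerate}[(i)]
\item Every compactly supported perturbation with $\mathcal{E}<0$ grows exponentially. More precisely, for some $c>0$ and all large $t$, the local observable $O(t)=\langle y(0),u(t)\rangle+\langle y(t),u(0)\rangle$ satisfies
\[
O(t)\geq c\,e^{\lambda t},\qquad\lambda^2=|\mathcal{E}|/T(u(0)).
\]
\item We have $\lambda_*>0$ if and only if $\mathcal{E}<0$ for some admissible perturbation.
\item If $\lambda_*<\infty$, every local observable of every compactly supported perturbation is $O\big((1+t)e^{\lambda_*t}\big)$.
\end{enumerate}
Thus either $\mathcal{E}\geq0$ on all admissible perturbations and the observables in (iii) grow at most linearly, or there is exponential growth. In the latter case, $\lambda_*$ is the supremum of the growth rates.
\end{theorem}

\subsection{Instability}

Let $\mathscr{H}$ be the Hilbert space obtained from $(\mathcal{Y},K)$ by dividing out null vectors and completing. By Lemma \ref{kinetic}, each $u\in\mathcal{X}$ is represented by a vector $\hat u\in\mathscr{H}$, with
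\[
K(y',\hat u)=\langle y',u\rangle\quad\text{for all }y'\in\mathcal{Y},\qquad K(\hat u)=T(u).
\]
Along a compactly supported solution, (\ref{eom}) gives $\frac{\upd}{\upd t}\langle y',u\rangle=K(y',y)$. So $\hat u(t)=\hat u(0)+\int_0^ty(s)\,\upd s$ in $\mathscr{H}$. The function $I(t)=T(u(t))$ is therefore smooth, and
\begin{equation}
I'=2\langle y,u\rangle,\qquad I''=2K(y)-2U(u)=4K(y)-2\mathcal{E},\qquad I'^2\leq4IK(y).\label{virial}
\end{equation}

Suppose that $\mathcal{E}<0$. Then $U(u(t))<0$, so $I(t)>0$, for all $t$. Since $I''\geq2|\mathcal{E}|$, there is a first time $t_0\geq0$ at which $I'\geq0$. Moreover $I_0=I(t_0)\leq I(0)$, and $I'>0$ for $t>t_0$. Put $\lambda_0^2=|\mathcal{E}|/I_0\geq\lambda^2$. By (\ref{virial}),
\[
(\log I)''\geq2|\mathcal{E}|/I .
\]
Multiply by $(\log I)'$ and integrate from $t_0$. For $Y=(I/I_0)^{1/2}$, the result is $Y'^2\geq\lambda_0^2(Y^2-1)$. As $Y>1$ for $t>t_0$, this gives $Y\geq\cosh\lambda_0(t-t_0)$, and then
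\begin{equation}
I'(t)=2I_0YY'\geq\lambda_0I_0\sinh2\lambda_0(t-t_0),\qquad t\geq t_0.\label{growth}
\end{equation}

The quantity $I$ is not local, but its derivative can be measured locally at a later time. For fixed $t$, the reflection $s\mapsto(u(2t-s),-y(2t-s))$ is also a solution. Its symplectic product with the original solution is
\[
\langle y(s),u(2t-s)\rangle+\langle y(2t-s),u(s)\rangle ,
\]
and this is independent of $s$. Comparing $s=2t$ with $s=t$, we find
\[
O(2t)=2\langle y(t),u(t)\rangle=I'(t).
\]
Together with (\ref{growth}), this proves (i).

For (ii), suppose that $(u,y)$ is admissible and $\mathcal{E}<0$. Lemma \ref{kinetic} gives $U(u)<0$, and Lemma \ref{density} gives an element of $\mathcal{X}$ with negative potential energy. So $\lambda_*>0$. The converse is immediate. Applying (i) to data $(u,0)$ shows that every rate below $\lambda_*$ is reached or exceeded.

\subsection{Stability}

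Suppose that $\lambda_*<\infty$. Then $U\geq-\lambda_*^2T$ on $\mathcal{X}$, so $K(y(t))\leq|\mathcal{E}|+\lambda_*^2I(t)$. Hence
\[
\sqrt{I(t)}\leq\sqrt{I(0)}+\int_0^t\Big(\sqrt{|\mathcal{E}|}+\lambda_*\sqrt{I(s)}\Big)\upd s .
\]
By Gr\"onwall's inequality, $\sqrt I$ and $\sqrt{K(y)}$ are both $O((1+t)e^{\lambda_*t})$. Lemma \ref{kinetic} bounds the observable (\ref{obs}) by $\sqrt{K(y')I(t)}+\sqrt{K(y(t))T(u')}$. This proves (iii), and completes the proof of Theorem \ref{main}.

\section{An Application: The Gubser-Mitra Conjecture}

Now let $\Sigma=\bar\Sigma\times T^{d-n}$ with $d>n$, and let all background fields be invariant under the torus. We single out one circle, with coordinate $z$, and assume that $h$ is block diagonal with respect to $\bar\Sigma$, this circle and the remaining circles. Put $\rho=|\partial_z|$, normalised to tend to $1$ at infinity. No symmetry of $\bar\Sigma$ is assumed. All integrals and extensive quantities in this section are per unit length in $z$, so they do not depend on the period of $z$.

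We assume that the gauge fields fall into two classes, not coupled by $G$. For the \emph{mobile} fields, $H^I=\upd z\wedge J^I$ with $\imath_{\partial_z}J^I=0$. An example is the dual of an electric charge smeared along $z$. For the \emph{frozen} fields, $\imath_{\partial_z}H^I=0$, and we set $J^I=0$. An example is the charge of a magnetic string. The Bianchi identity prevents a frozen charge from varying with $z$. So only the mobile charges $Q_j$ belong in the thermodynamic ensemble, as is well known \cite{GubserD2,EHNO}.

We suppose that the brane lies in a smooth family of such solutions on $\Sigma$, with fixed asymptotic torus, labelled by the ADM mass $M$ and the $Q_j$. We require (\ref{falloff}) to hold also for the first two derivatives with respect to these parameters. That the $Q_j$ are the only charges which vary means that
\begin{equation}
H=H_0+\sum_jQ_j\,\upd z\wedge\omega_j+\upd\alpha_* .\label{family}
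\end{equation}
Here $H_0$ (frozen) and $\omega_j$ (mobile, with $\imath_{\partial_z}\omega_j=0$) are fixed, closed, invariant forms which are $\mathcal{O}(\jx^{1-n})$. The invariant form $\alpha_*$ and its parameter derivatives are $\mathcal{O}(\jx^{2-n})$, and its mobile components are multiples of $\upd z$.

Let $\bm H$ be the Hessian of $\mathcal{A}(M,Q_j)$. The brane is \emph{thermodynamically unstable} if $\bm H$ has a positive eigenvalue. The potentials, the enthalpy and the speed of sound are
\begin{equation}
\Phi^j=\int N\,GH\cdot(\upd z\wedge\omega_j),\qquad\mathcal{W}=2\kappa\mathcal{A}+\Phi^jQ_j,\qquad c_s^2=-\frac{2\kappa}{\mathcal{W}}\,\bm v_*^T\bm H\bm v_*,\quad\bm v_*=(\mathcal{W},Q_j).\label{cs}
\end{equation}
We show below that $\mathcal{W}>0$. By the first law, $\bm v_*$ is the direction in which $\mathcal{A}$ and the $Q_j$ scale together. So $c_s^2$ is the usual derivative of the pressure $\mathcal{W}-M$ with respect to $M$ at fixed $Q_j/\mathcal{A}$.

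\begin{theorem}\label{GMthm}
Suppose that $\bm H$ has $n_+\geq1$ positive eigenvalues. There are $k_0,c>0$, independent of the period of $z$, such that the following hold for each wavenumber $0<k<k_0$ allowed by that period.
\begin{enumerate}[(i)]
\item There is an $n_+$-dimensional space of compactly supported, time-symmetric data of wavenumber $k$, whose nonzero elements all grow exponentially, in the sense of Theorem \ref{main}(i), with $\lambda\geq ck^2$.
\item If $c_s^2<0$, there are such data with $\lambda\geq(|c_s|-o(1))k$ as $k\to0$.
\end{enumerate}
\end{theorem}

For the Schwarzschild brane, $\mathcal{A}\propto M^{(n-1)/(n-2)}$, and (\ref{cs}) gives $|c_s|=(n-1)^{-1/2}$. This is the slope of the Gregory-Laflamme dispersion relation found in \cite{CEH}.

In the proof we use complex perturbations proportional to $e^{ikz}$, and the Hermitian extensions of $U$ and $\|\cdot\|^2$. Taking the real part halves both, so their ratio is unaffected.

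\subsection{Perturbations Within the Family}

Let $\bm v=(\delta M,\delta Q_j)$, and let $u_0$ be the derivative of the family in this direction. Its components are $q_0$, $\psi_0$ and
\[
\delta H=\upd z\wedge\omega+\upd\alpha,\qquad\omega=\sum_j\delta Q_j\,\omega_j,\quad\alpha=\delta\alpha_* .
\]
Put $\gamma=\delta\mathcal{A}/\mathcal{A}$. The surface $B$ is minimal in every member of the family. So, after pulling the family back by diffeomorphisms of $\bar\Sigma$ as in section \ref{gauge}, we may assume that $u_0$ is Gaussian on the collar and that $\tr q_0=2\gamma+O(r^2)$.

For a variation with the fall-off (\ref{falloff}) and the form (\ref{family}), the integration by parts leading to (\ref{first}) gives $\delta\mathcal{V}=-\delta M+\Phi^j\delta Q_j$. Along the family, $\mathcal{C}=0$ and so $\mathcal{V}=-2\kappa\mathcal{A}$, with $\kappa$ held fixed. Differentiating once gives the first law, $\delta M=2\kappa\delta\mathcal{A}+\Phi^j\delta Q_j$. Now differentiate twice along a straight line in parameter space. The second derivatives of the fields contribute $-\delta^2M+\Phi^j\delta^2Q_j=0$, and we recover the identity of \cite{HW,Keir},
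\begin{equation}
U(u_0)=-2\kappa\,\bm v^T\bm H\bm v.\label{hess}
\end{equation}
The integrand of $U(u_0)$ is $O(\jx^{2-2n})$, and so is integrable. This includes the mass term, because the linearised scalar field equation gives $V_{,AB}\psi_0^B=O(\jx^{-n})$.

If $\bm v=\bm v_*$, then $\gamma=1$ and $U(u_0)=\mathcal{W}c_s^2$. In this case (\ref{family}) allows us to take $\omega=J$, by absorbing an exact form into $\upd\alpha$, and we do so.

\subsection{The Test Perturbation}

Let $R=1/k$, and let $L\geq1/k$ be a parameter. Put $g_0=-\gamma\vartheta(r)$, and define
\begin{equation}
u_1=\eta_Re^{ikz}\Big(q_0,\ \psi_0,\ \alpha+\frac{\omega}{ik}\Big),\qquad u_2=u_1+\Gamma\Big(\frac{g_0e^{ikz}}{ik}\partial_z\Big).\label{u1}
\end{equation}
For any invariant function $g$,
\begin{equation}
\Gamma\Big(\frac{ge^{ikz}}{ik}\partial_z\Big)=e^{ikz}\Big(2\rho^2g\,\upd z^2+\frac{2\rho^2}{ik}\upd g\odot\upd z,\ 0,\ \frac{gJ}{ik}\Big).\label{stretch}
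\end{equation}
So near $B$ the perturbation $u_2$ is Gaussian, and its trace is $O(r^2)$. Its potential there is $e^{ikz}(\alpha+(\omega-\gamma J)/ik)$. This is $O(1/k)$ in general, and $O(1)$ if $\bm v=\bm v_*$.

The perturbation $\chi_Lu_2$ is compactly supported in $\So$, but it violates the constraint. Write $\sC(\chi_Lu_2)=e^{ikz}e$, so that
\[
e^{ikz}e=\chi_L\sC u_1+[\sC,\chi_L]u_2 .
\]
By Lemma \ref{bounds}(c), the commutator and its tangential derivatives are $O(1/kL)=O(1)$. It is supported in $r\leq e^{-L}$. We claim that
\begin{equation}
e^{-ikz}\,\sC u_1=k^2\,\mathcal{O}(\jx^{2-n}),\label{error}
\end{equation}
uniformly in $k$. We know that $\sC u_0=0$, so only derivatives of $\eta_Re^{ikz}$ contribute. The field strength of $u_1$ is
\[
e^{ikz}\Big(\eta_R\,\delta H+ik\eta_R\,\upd z\wedge\alpha+\upd\eta_R\wedge\big(\alpha+\omega/ik\big)\Big).
\]
The second term is orthogonal to $GH$: its mobile components vanish, and the frozen components of $GH$ have no $\upd z$ leg. Since $q_0$ is block diagonal, the metric contributes no term linear in $k$. Its term quadratic in $k$ is $-k^2\eta_R\rho^{-2}(\tr q_0-q_0{}^z{}_z)$. The terms containing derivatives of $\eta_R$ lie in $R\leq|x|\leq2R$ and are $\mathcal{O}(\jx^{-n})$. This proves (\ref{error}).

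We correct the error using an invariant vector field $X$ on $\bar\Sigma$. Put $w_X=2e^{ikz}X^\flat\odot\upd z$, which is traceless. Then $\dv(w_X/N)$ has $z$-component $e^{ikz}\dv(X/N)$, and components $ike^{ikz}X^\flat/N\rho^2$ along $\bar\Sigma$. Equation (\ref{traceless}) gives
\begin{equation}
\sC w_X=-\frac{ike^{ikz}}{N}\Big(\frac{N^2}{\rho^2}\dv\frac XN+\dv\frac{NX}{\rho^2}\Big)=-2ik\,e^{ikz}\rho^{-1}\dv(X/\rho).\label{key}
\end{equation}
The matter fields do not appear in (\ref{key}). This is why no hypothesis on $V$ is needed.

To solve for $X$ with compact support, we must first remove the integral $\int\rho e$, which is $O(1)$ by (\ref{error}). Let $\varphi\geq0$ be a nonzero smooth function supported in $1<|x|<2$, and set
\[
w_0=e^{ikz}R^{2-n}\varphi(x/R)\,\delta_{ij}\upd x^i\upd x^j,\qquad e_0=e^{-ikz}\sC w_0=k^2\mathcal{O}(\jx^{2-n}).
\]
On the support of $w_0$, the background is flat up to relative errors $O(R^{2-n})$. In flat space, the terms in $e_0$ with $x$-derivatives integrate to zero, and the remaining term is $-nk^2R^{2-n}\varphi(x/R)$. Hence $\int\rho e_0$ has a nonzero limit as $k\to0$. So there is a constant $\mu=O(1)$ with $\int\rho(e+\mu e_0)=0$.

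Lemma \ref{divergence} in appendix \ref{appB} now provides a solution of
\[
\dv(X/\rho)=\rho(e+\mu e_0)/2ik
\]
which vanishes for $r\leq e^{-2L}$ and for $|x|\geq5R$. For $r\geq r_0/2$ it satisfies $X=k\,\mathcal{O}(\jx^{3-n})$. For $r\leq r_0/2$, the field $X$ and its tangential derivatives are $O(kr+k^{-1}\min(r,e^{-L}))$. There $\partial_rX$ is $O(k)$, apart from a term $O(1/k)$ supported in $r\leq e^{-L}$. By (\ref{key}),
\[
u=\chi_Lu_2+w,\qquad w=\mu w_0+w_X,
\]
satisfies $\sC u=0$ exactly, and is compactly supported in $\So$. It depends linearly on $\bm v$. Since $n\geq3$ and $e^{-L}\leq e^{-1/k}$,
\begin{equation}
\|w\|_1^2\lesssim R^{2-n}+k^2\int_{\jx\leq5R}\jx^{4-2n}+k^{-2}e^{-L}=O(k).\label{w}
\end{equation}

\subsection{The Potential Energy}

Put $u_B=(1-\chi_L)u_2$. Then $u$ differs from $u_1-u_B+w$ by the gauge term in (\ref{u1}). Since $\partial_zN=0$, equation (\ref{id1}) shows that this term is $U$-orthogonal to every perturbation. Thus $U(u)=U(u_1-u_B+w)$.

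On the support of $u_1$ we have $k\lesssim\jx^{-1}$. So the integrand of $U(u_1)$ is $O(\jx^{2-2n})$, and $\tn{u_1}=O(1)$, uniformly in $k$. The integrand converges pointwise to that of $U(u_0)$, and dominated convergence gives $U(u_1)\to U(u_0)$.

The leading contribution to $\tn{u_B}^2$ comes from $\int N|\nabla\chi_L|^2\lesssim1/L$. Our bounds on $u_2$ near $B$ give $\tn{u_B}^2\lesssim1/k^2L$ in general, and $\tn{u_B}^2\lesssim1/L$ if $\bm v=\bm v_*$. We choose
\[
L=L_0/k^2\quad\text{in case (i)},\qquad L=1/k\quad\text{in case (ii)},
\]
where $L_0\geq1$ is a constant. Lemma \ref{bounds}(a) controls the terms in $U(u)$ which involve only $u_1$ and $u_B$. Lemma \ref{bounds}(b) and (\ref{w}) control those which involve $w$. By (\ref{hess}), as $k\to0$,
\begin{align}
U(u)&=-2\kappa\,\bm v^T\bm H\bm v+\big(O(L_0^{-1/2})+o(1)\big)|\bm v|^2&&\text{in case (i)},\label{Ui}\\
U(u)&=\mathcal{W}c_s^2+o(1)&&\text{in case (ii)}.\label{Uii}
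\end{align}
Fix $L_0$ large. For small $k$, (\ref{Ui}) then gives $U(u)\leq-c'|\bm v|^2$, with $c'>0$, for all $\bm v$ in the span of the positive eigenvectors of $\bm H$. In particular, the map $\bm v\mapsto\mathrm{Re}\,u$ is injective on this span.

\subsection{The Growth Rate}

By Theorem \ref{main}(i), it remains to bound $T$. By Lemma \ref{kinetic}, we may do so in any traceless gauge. Put
\[
f=N^2/\rho^2,\qquad g=\gamma(f-1).
\]
Then $g=-\gamma+O(r^2)$ near $B$, and $g=\mathcal{O}(\jx^{2-n})$. Lemma \ref{divergence} gives an invariant vector field $\zeta$ on $\bar\Sigma$ with $2\dv\zeta=-(\tr q_0+2g)$. It is $O(r^3)$ near $B$ and $\mathcal{O}(\jx^{3-n})$ at infinity. Consider
\[
u'=u+\Gamma\Big(\chi_L\eta_Re^{ikz}\Big(\zeta+\frac{g-g_0}{ik}\partial_z\Big)\Big).
\]
Using (\ref{u1}) and (\ref{stretch}) to collect the terms of order $1/k$, we find
\[
u'=\frac{\chi_L\eta_Re^{ikz}}{ik}\big(2\rho^2\,\upd g\odot\upd z,\ 0,\ \omega+gJ\big)+u'' .
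\]
The remainder $u''$ is $O(\jx^{2-n})$, uniformly in $k$, and is supported in $r\geq e^{-2L}$, $|x|\leq5R$. Therefore $\|u''\|^2=O(L+1/k)$.

The trace of $u'$ is $e^{ikz}\theta$, where $\theta=2\zeta(\chi_L\eta_R)+\mu e^{-ikz}\tr w_0$. This function is supported in two regions. In $r\leq e^{-L}$ we have $\theta=O(r^2)$ and $\nabla\theta=O(r)$. In $R\leq|x|\leq2R$ we have $\theta=\mathcal{O}(\jx^{2-n})$. We remove the trace by adding (\ref{stretch}), with $-\theta/2$ in place of $g$. The squared norm of the added term is $O(1/k)$. Hence the bound on $\sqrt T$ supplied by Lemma \ref{kinetic} is at most
\begin{equation}
\frac1k\bigg(\int\chi_L^2N^{-1}\Big(\rho^2|\nabla g|^2+G(\omega+gJ)\cdot(\omega+gJ)\Big)\bigg)^{1/2}+O\big(\sqrt L\big).\label{Tbound}
\end{equation}

In case (i), the integral is $O(L)$, because $N^{-1}\lesssim1/r$ near $B$ and the integrand is $O(\jx^{2-2n})$ at infinity. So $T=O(k^{-4})|\bm v|^2$. Together with (\ref{Ui}), this proves (i).

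In case (ii), $\gamma=1$ and $\omega+gJ=fJ$, and we can evaluate the integral without the cut-off. For a static function $s$, the spacetime wave operator is $\Box s=N^{-1}\dv(N\nabla s)$. The spacetime Ricci tensor has $R^t{}_t=-\Box\log N$ and $R^z{}_z=-\Box\log\rho$. In the difference of the corresponding Einstein equations, the scalars and the frozen fields cancel, leaving
\begin{equation}
\Box\log f=\rho^{-2}GJ\cdot J .\label{smarr}
\end{equation}
Consequently
\[
N^{-1}\big(\rho^2|\nabla f|^2+f^2GJ\cdot J\big)=Nf\big(|\nabla\log f|^2+\Box\log f\big)=\dv(N\nabla f).
\]
The field $N\nabla f$ vanishes on $B$. Since $f\to1$, its flux at infinity equals that of $N\nabla\log f$. On $B$ we have $N\partial_r\log f=2\kappa$, so (\ref{smarr}) shows that this flux is
\[
2\kappa\mathcal{A}+\int N\rho^{-2}GJ\cdot J=2\kappa\mathcal{A}+\Phi^jQ_j=\mathcal{W}.
\]
For the first equality we used (\ref{family}) and the fact that $NGH$ is co-closed. This identity also shows that $\mathcal{W}>0$. Since $L=1/k$, the square of (\ref{Tbound}) is at most $(\mathcal{W}+o(1))/k^2$. Combining this with (\ref{Uii}) gives
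\[
\lambda^2=-U/T\geq(-c_s^2-o(1))\,k^2,
\]
which completes the proof of Theorem \ref{GMthm}.

\section{Conclusion}

For static black holes in the theories (\ref{lag}), the canonical energy decides exactly whether compactly supported perturbations can grow exponentially, and (\ref{rayleigh}) gives the optimal rate. The proof makes no use of null infinity, and so applies equally in four dimensions, in odd dimensions and to massive scalars. For static branes, thermodynamic instability implies exponential growth at all long wavelengths, whatever the scalar potential. The bounds $ck^2$ and $|c_s|k$ have the forms expected for unstable diffusion and sound modes.

Our argument relies on time reflection symmetry. It does not cover rotating solutions, or solutions in which the same gauge field has both electric and magnetic parts, although these are included in the weaker criterion of \cite{Keir}. We have constructed growing solutions rather than normal modes, and we have not proved upper bounds matching those of Theorem \ref{GMthm}. Finally, no converse of Theorem \ref{GMthm} should be expected in this generality, since thermodynamically stable branes can be destabilised by their scalar fields \cite{FGM}.

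\appendix

\section{The Maximal Slicing Equation}\label{appA}

\begin{lemma}\label{range}
The functions $N^{-1}\dv(N^2\nabla f)$, with $f\in C_c^\infty(\So)$, are dense in $L^2(\Sigma,N\,\upd v)$.
\end{lemma}

\begin{proof}
It suffices to approximate $s\in C_c^\infty(\So)$. Exhaust $\So$ by smooth, relatively compact domains, and solve $\dv(N^2\nabla f_j)=Ns$ on each with zero boundary values. Since $n\geq3$, Hardy's inequality bounds $\int|x|^{-2}f_j^2$ over the asymptotic region by a multiple of $\int N^2|\nabla f_j|^2$. By Poincar\'e's inequality, the same integral controls the $L^2$ norm of $f_j$ on each compact subset of $\So$. Multiplying the equation by $f_j$ then shows that $\int N^2|\nabla f_j|^2$ is bounded.

Interior estimates bound $f_j$ near the support of $s$, and the maximum principle then bounds it everywhere. A subsequence converges to a smooth, bounded solution $f$, for which $|\nabla f|^2+|x|^{-2}f^2$ is integrable near infinity. Consider the ball of radius $r/2$ about a point at a small distance $r$ from $B$. After rescaling this ball to unit size and dividing by $r^2$, the coefficients of the equation are uniformly controlled. So $|\nabla f|\lesssim1/r$.

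Now consider $N^{-1}\dv(N^2\nabla(\chi_L\eta_Rf))-s$, for large $L$ and $R$. On $e^{-2L}\leq r\leq e^{-L}$ it is $O(1/rL)$, which contributes $O(1/L)$ to its squared norm. On $R\leq|x|\leq2R$ it is $O(|\nabla f|/R+|f|/R^2)$, which contributes $O(R^{-2})$. Elsewhere it vanishes.
\end{proof}

\section{Compactly Supported Solutions of the Constraint}\label{appB}

The next lemma is of a type familiar from gluing constructions \cite{Corvino,Delay,IMOT}. We give a direct proof of the version we need. For a compact set $S$, let $C_S^\infty$ denote the smooth functions supported in $S$.

\begin{lemma}\label{local}
Let $S\subset\So$ be compact and the closure of its interior. Suppose that $e_j\to0$ in $C^\infty_S$, and that each $e_j$ is the image under $\sC$ of a smooth perturbation compactly supported in $\So$. Then $e_j=\sC w_j$, where $w_j\to0$ in $C^\infty$ with support in a fixed compact subset of $\So$.
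\end{lemma}

\begin{proof}
We first construct a continuous linear map $\mathsf R$, from $C_S^\infty$ to metric perturbations with fixed compact support, such that $\sC\mathsf R=1-\mathsf Z$, where $\mathsf Z:L^2(S)\to C_S^\infty$ is continuous.

In terms of $\tau=q-(\tr q)h$, which determines $q$, we have $\sC q=-\nabla_a\nabla_b\tau^{ab}+m_{ab}\tau^{ab}$ for a smooth symmetric tensor $m$. Consider the system
\begin{equation}
-\nabla_av^a+m_{ab}\tau^{ab}=s^0,\qquad\nabla_b\tau^{ab}-v^a=s^a,\label{system}
\end{equation}
in which $\tau$ need not be symmetric. Since $\nabla_a\nabla_b\tau^{[ab]}=0$, the symmetric part of a solution satisfies $\sC q=s^0-\nabla_as^a$.

In a coordinate cube, (\ref{system}) has the form $\sum_b(\partial_b+M_b)\Theta^b=s$. Here $\Theta^b=(-v^b,\tau^{ab})\in\mathbb{R}^{d+1}$, and the $M_b$ are smooth matrices. For each $b$, let $E_b$ be a smooth invertible matrix solving $(\partial_b+M_b)E_b=0$, and let $\beta_b(x^b)$ be a bump function of unit integral. For $s$ compactly supported in the cube, put
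\[
\mathsf S_bs=\beta_bE_b\int E_b^{-1}s\,\upd x^b,\qquad\Theta^b=E_b\int_{-\infty}^{x^b}E_b^{-1}(s-\mathsf S_bs)\,\upd x^b .
\]
Then $\Theta^b$ is compactly supported in the cube, and $(\partial_b+M_b)\Theta^b=s-\mathsf S_bs$. Apply this for $b=1,\dots,d$ in turn, each time to the previous remainder. This solves (\ref{system}) up to the remainder $\mathsf S_d\cdots\mathsf S_1s$. That operator has a smooth kernel, and its range is supported in the product of the supports of the $\beta_b$. If the cube meets the interior of $S$, we can place this product inside $S$. A finite partition of unity on $S$ now gives $\mathsf R$ and $\mathsf Z$.

The operator $\mathsf Z$ is compact on $L^2(S)$. Composing it with an orthogonal projection of finite rank, we write $\mathsf Z=\mathsf Z_0+\mathsf Z_1$. Both terms map $L^2(S)$ into $C_S^\infty$, the first has finite rank, and $\|\mathsf Z_1\|_{L^2}<1$. Then $(1-\mathsf Z_1)^{-1}=1+\mathsf Z_1(1-\mathsf Z_1)^{-1}$ is continuous on $C_S^\infty$. So $\mathsf R'=\mathsf R(1-\mathsf Z_1)^{-1}$ satisfies $\sC\mathsf R'=1-\mathsf P$, where $\mathsf P$ is continuous and of finite rank.

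The functions $\mathsf Pe_j=e_j-\sC\mathsf R'e_j$ tend to zero. They lie in a fixed finite-dimensional space, all of whose elements are images under $\sC$ of compactly supported perturbations. Choose a linear right inverse $\mathsf R''$ of $\sC$ on that space, and set $w_j=\mathsf R'e_j+\mathsf R''\mathsf Pe_j$.
\end{proof}

\begin{lemma}\label{divergence}
On a brane, let $s=\mathcal{O}(\jx^{2-n})$ be invariant under the torus. There is an invariant vector field $Z=\mathcal{O}(\jx^{3-n})$, tangent to $\bar\Sigma$ and linear in $s$, such that $\dv Z=s$ and
\begin{equation}
Z=\frac{1}{\sqrt\sigma}\Big(\int_0^rs\sqrt\sigma\,\upd r\Big)\partial_r\qquad\text{for }r\leq r_0/2.\label{Z}
\end{equation}
The bounds on $Z$ for $r\geq r_0/2$ depend only on the bounds on $s$ there, and on the $C^j(B)$ norms of $\int_0^{r_0/2}s\sqrt\sigma\,\upd r$. If $\int s=0$ and $s$ vanishes for $|x|\geq2R$, with $R$ large, then $Z$ can be chosen to vanish for $|x|\geq5R$, with bounds independent of $R$.
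\end{lemma}

\begin{proof}
We work with densities on $\bar\Sigma$. Subtracting the divergence of $\vartheta$ times (\ref{Z}), we may assume that $s$ vanishes for $r\leq r_0/2$. Split $s$ into a part with fixed compact support and a part supported in the asymptotic region. By the Poincar\'e lemma with compact supports, the first part is a divergence plus a multiple of a fixed bump function in the asymptotic region, with continuous linear dependence on $s$. For a source in the asymptotic region, integrate outwards along the rays of $\mathbb{R}^n$. This gives a radial field of size $|x|^{1-n}\int^{|x|}\varrho\,\upd\varrho=O(|x|^{3-n})$, with the corresponding bounds on derivatives.

For the last statement, multiply $Z$ by $\eta_{2R}$. The resulting error is $\mathcal{O}(\jx^{2-n})$, is supported in $2R\leq|x|\leq4R$, and has zero integral. We remove it by applying the Poincar\'e lemma on the fixed annulus $1<|x|<5$ and rescaling by $R$. This adds a field which is $\mathcal{O}(\jx^{3-n})$.
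\end{proof}

\end{document}
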